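\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\K{{\mathbb K}}
\def\n{{\mathfrak n}}
\def\e{{\mathfrak e}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\M{{\mathcal M}}
\def\x{{\mathbf x}}
\def\y{{\mathbf y}}

\begin{document}
\title{Non-abelian cocycles over commuting ergodic automorphisms of nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smooth real-valued cocycles over a $\Z^k$-action by nilmanifold automorphisms are known to be cohomologous to constants whenever the action contains a $\Z^2$ whose non-zero elements are ergodic. We solve the corresponding classification problem for cocycles with values in an arbitrary Lie group. No element of the action has to be Anosov, and the cocycle need not be small or bunched. Every smooth principal extension of the action is shown to be homogeneous. Moreover, every smooth matrix cocycle has a smooth Lyapunov splitting and is virtually a direct sum of constant cocycles twisted by theta line bundles. The twists disappear when no non-zero class in the second rational cohomology has a finite orbit.
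\end{abstract}

\section{Introduction}
Since the work of Liv\v sic it has been understood that a hyperbolic map has a very large first cohomology, with one invariant for each periodic orbit. Katok and Spatzier \cite{KS} discovered that this abundance disappears for the standard Anosov actions of higher rank, over which every smooth real-valued cocycle is cohomologous to a constant. Hyperbolicity turned out to be inessential, see \cite{KK} for tori. The definitive statement for automorphisms of nilmanifolds is due to Gorodnik and Spatzier \cite{GS}, who only assume that the action contains a $\Z^2$ whose non-zero elements are ergodic.

The same problem for non-commutative Lie groups has remained open in this generality; the monograph \cite{KN} gives an account of the subject. The geometric method of Katok, Ni\c tic\u a and T\"or\"ok \cite{KNT}, developed in \cite{NT,DK1,KN1} and by Damjanovi\'c and Xu \cite{DX}, works under two kinds of restrictions. The cocycle has to be close to the identity, compact-valued or bunched, so that it admits holonomies along the stable leaves. The holonomies must then reach every direction of the base, and on tori and nilmanifolds the method has accordingly been applied to Anosov actions, with no negatively proportional exponents. Yet there are higher rank ergodic actions with no Anosov element, even on tori \cite{DK2}. For these, the paths along stable leaves issuing from a point fill only a set of measure zero.

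The present paper removes both kinds of restrictions. Under exactly the hypothesis of \cite{GS}, we prove that every smooth extension of the action to a principal bundle, with any Lie structure group, is homogeneous (Theorem \ref{main}). For matrix cocycles this leads to an explicit normal form (Theorem \ref{theta}) and to a cohomological criterion for virtual constancy (Corollary \ref{criterion}). There are two main steps. The first shows that the Lyapunov exponents of any smooth linear cocycle are attained uniformly at all points, so that holonomies always exist. Its closest precedent is the work of Rodriguez Hertz and Wang \cite{RW} on the derivative cocycle of an Anosov action. The second step deals with the neutral directions, where small divisors appear. In perturbative settings these have been handled by KAM schemes \cite{RH,DK2}. We use instead the fact that almost parallel sections form a finite-dimensional space on which the dynamics still acts.

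\section{Preliminaries and notations}
Throughout, $X=N/\Gamma$ is a compact nilmanifold of positive dimension, with Haar measure $\mu$ and base point $o=e\Gamma$. Here $N$ is a simply connected nilpotent Lie group of class $s_N$, with Lie algebra $\n$. We use a right-invariant metric and put $|n|=\|\log n\|$. Smooth means $C^\infty$. The group $\Z^k$ acts by automorphisms of $N$ preserving $\Gamma$. We write $a(n)$, $aY$, $ax$ for the action on $N$, $\n$, $X$, and $a^j$ for the transformation given by $ja$. Our standing hypothesis is that
\begin{center}
\emph{there is a subgroup $\Sigma\cong\Z^2$ of $\Z^k$ whose non-zero elements are ergodic on $X$.}
\end{center}
A property holds \emph{virtually} if it does after $\Z^k$ is replaced by a subgroup of finite index and $\Gamma$ by an invariant subgroup of finite index.

We view $\Sigma$ as the integer lattice in $\R^2$ and denote by $[p]$ the integer part of $p\in\R^2$. There is a grading $\n=\bigoplus_\chi\n_\chi$ by linear functionals on $\R^2$, the \emph{weights}, such that $\log\|aY\|=\chi(a)+o(\|a\|)$ for $a\in\Sigma$ and unit vectors $Y\in\n_\chi$. Let $\Delta$ be the set of non-zero weights. A convex cone $S\subset(\R^2)^*$ defines a subalgebra $\n_S=\bigoplus_{\chi\in S}\n_\chi$ and a subgroup $N_S$. If $S$ is partitioned into finitely many convex cones, multiplication maps the product of the corresponding subgroups diffeomorphically onto $N_S$, as one sees by induction on the lower central series. A \emph{half-plane} is always a set $\{\chi:\chi(b)>0\}$ with $b\neq0$.

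The standing hypothesis is used through the next lemma, a variant of the equidistribution results in \cite{GS}.

\begin{lemma}\label{equi}
For every half-plane $S$ there are $Y_S\in\n_S$ and $c,C>0$ with the following property. Let $x(j)=\exp((u_1+jw_1)Y_1)\cdots\exp((u_r+jw_r)Y_r)x_0$, where $x_0\in X$, $u_i,w_i\in\R$, $Y_i\in\n$ and $\sum w_iY_i=Y_S$. Then
$$\Big|\frac1J\sum_{j=1}^Jf(x(j))-\int f\,d\mu\Big|\leq CJ^{-c}\|f\|_{\rm Lip}$$
for every Lipschitz function $f$ and every $J\geq1$.
\end{lemma}
\begin{proof}
Let $E$ be the image of $\n_S$ in $\n/[\n,\n]=\R^m$, and let $E'$ be the smallest rational subspace containing it. Suppose $E'\neq\R^m$, and write $S=\{\chi(b)>0\}$. The weights on $\R^m/E'$ are non-positive at $b$ and add up to zero, so they all vanish at $b$. The elements $[jb]$ then have bounded eigenvalues on this quotient, and hence finitely many characteristic polynomials. Two distinct ones must agree on a common eigenvector, and their difference is not ergodic. Thus $E'=\R^m$.

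The space $E$ has a basis $e_1,\ldots,e_p$ over a real number field. Choose a real algebraic $\vartheta$ of degree greater than $p$ over that field, and let $Y_S$ be a lift of $v=\sum\vartheta^ie_i$. For $0\neq\eta\in\Z^m$ we have $\eta\cdot v\notin\Z$, so $\dist(\eta\cdot v,\Z)\geq c|\eta|^{-C}$ by Liouville's inequality. Now $x(j)$ is a polynomial sequence adapted to the lower central series, with constant increment $v$ on the horizontal torus. By the quantitative Leibman theorem of Green and Tao \cite[Theorem 2.9]{GT}, if the left-hand side exceeds $\delta\|f\|_{\rm Lip}$, with $\delta<1/2$, there is an $\eta$ with $0<|\eta|\leq C\delta^{-C}$ and $\dist(\eta\cdot v,\Z)\leq C\delta^{-C}/J$. Comparing the two inequalities gives the claim.
\end{proof}
In particular, after a change of constants, the points $\exp(jY_S)x$ with $1\leq j\leq J$ are $CJ^{-c}$-dense for every $x$.

An \emph{equivariant bundle} is a smooth complex vector bundle $V\to X$, of rank $d$, with an action of $\Z^k$ by smooth bundle automorphisms $A_a(x):V_x\to V_{ax}$. Real bundles are treated by complexification. Matrix cocycles are the actions on trivial bundles, and two of them are smoothly cohomologous exactly when they are isomorphic as equivariant bundles. A \emph{constant} bundle is $X\times\C^d$ with $A_a(x)$ independent of $x$. We embed $V$ in a trivial Hermitian bundle and extend linear maps between fibres by zero on orthogonal complements. In this way sections and bundle maps become vector and matrix functions. The norm and the Lipschitz constant of $A_a$ are at most exponential in $\|a\|$.

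Three standard results will be needed. By the multiplicative ergodic theorem \cite[Theorem 2.4]{BRW}, there are linear functionals $\lambda_1,\ldots,\lambda_d$ on $\R^2$, the \emph{exponents} of $V$, such that the $\lambda_i(a)$ are the Lyapunov exponents of $A_a$ with respect to $\mu$ for every $a\in\Sigma$. Put $h(b)=\max_i\lambda_i(b)$. Approximating $b$ by rational vectors, we get
\begin{equation}\label{met}
T^{-1}\log\|A_{[Tb]}\|\longrightarrow h(b)\quad\text{in }L^1(\mu),\qquad b\in\R^2.
\end{equation}
Next, a continuous invariant splitting $V=V'\oplus V''$ is \emph{dominated} for $a$ if
$$\gamma_j=\sup_x\|A_{ja}(x)|_{V'}\|\,\|(A_{ja}(x)|_{V''})^{-1}\|\longrightarrow0 .$$
It is determined by the ranks of the summands. By Bochi and Gourmelon \cite{BG}, it exists whenever the ratio of the two corresponding consecutive singular values of $A_{ja}(x)$ decays exponentially, uniformly in $x$. Finally, by the section theorem of Hirsch, Pugh and Shub \cite{HPS}, a dominated splitting is H\"older. If $Z\subset N$ is a connected invariant subgroup with Lie algebra $\mathfrak z$, and $\gamma_j\|a^{\pm j}|_{\mathfrak z}\|^r\to0$, then the splitting is also $C^r$ along the orbits of $Z$, with derivatives continuous on $X$.

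\section{General structure results on Lyapunov exponents}
The goal of this section is to make the convergence in \eqref{met} uniform. We perturb a given point so that its orbit is almost unchanged at the times lying in a polygon, and is more random at the times outside it. The behaviour outside the polygon will then determine the behaviour inside.

Fix a non-principal ultrafilter $\omega$ and numbers $T_m\to\infty$, and write $p_m=[T_mp]$. For a sequence $\x=(x_m)$ in $X$ and a sequence $v$ of unit vectors $v_m\in V_{x_m}$, put
$$D_\x(p,q)=\lim_\omega\frac{\log\|A_{q_m-p_m}(p_mx_m)\|}{T_m},\qquad f_v(p)=\lim_\omega\frac{\log\|A_{p_m}(x_m)v_m\|}{T_m}.$$
These functions and the exponents have a common Lipschitz constant $L_0$ depending only on $V$. Moreover, $D_\x(p,q)=\max_v(f_v(q)-f_v(p))$, so $D_\x$ satisfies the triangle inequality. We call $\x$ \emph{locally standard} on an open set if each of its points has a neighbourhood in which $D_\x(p,q)=h(q-p)$ holds, for $V$ and for all its exterior powers. Equivalently, the normalized logarithms of the singular values of $A_{q_m-p_m}(p_mx_m)$ tend to the numbers $\lambda_i(q-p)$.

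\begin{lemma}\label{segment}
Let $\x$ be locally standard near a segment $\{p+sb:0\leq s\leq t\}$. Then each function $s\mapsto f_v(p+sb)$ is convex and piecewise affine, with slopes among the $\lambda_i(b)$. Furthermore, for $\omega$-almost all $m$ there is a decomposition $V_{x_m}=\bigoplus_\sigma E_m^\sigma$ into non-zero subspaces, indexed by the distinct values of the $\lambda_i(b)$ and orthogonal for $\|A_{p_m}(x_m)\cdot\|$, such that the slope is constantly $\sigma$ when $v_m\in E_m^\sigma$.
\end{lemma}
\begin{proof}
Consider the symmetric space of Hermitian norms on $V_{x_m}$, with its distance divided by $T_m$. The ultralimit of these spaces is CAT(0). The norms $\|A_{q_m}(x_m)\cdot\|$, for $q$ in the segment, define a local geodesic of constant speed in it. In a CAT(0) space this is the unique geodesic between its endpoints \cite[II.1.4]{BH}, so it is a limit of geodesics of the symmetric spaces. In suitable bases the latter have the form $\|\sum c_ie_i\|^2=\sum|c_i|^2e^{2T_ms\sigma_{i,m}}$. Looking at a short subsegment, we see that the numbers $\lim_\omega\sigma_{i,m}$ are the $\lambda_i(b)$ in some order. Both claims follow from this formula.
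\end{proof}

We shall use the following remark twice. Suppose that a convex function on an interval of length $4l$ has oscillation less than $\gamma l$, and that its non-zero slopes have modulus at least $\gamma$. Then it is constant on the middle half of the interval.

\begin{lemma}\label{polygon}
Let $\Pi'\subset\Delta$ be such that $Q=\{p:\chi(p)\leq1\text{ for all }\chi\in\Pi'\}$ is compact. There is $\rho=\rho(V,Q)$ such that, if $\x$ is locally standard on $B(0,\rho)\setminus Q$, then $D_\x(p,q)=h(q-p)$ for all $p,q\in\partial Q$.
\end{lemma}
\begin{proof}
Choose a unit vector $b$ at which distinct exponents take distinct values, and use coordinates $p=sb+tb^\perp$. Let $2Q\subset B(0,r_0)$. Applied to the segment $|s|\leq\rho/2$, $t=r_0$, Lemma \ref{segment} gives subspaces $E_m^\lambda$ indexed by the distinct exponents. Take unit vectors $v_m\in E_m^\lambda$ and put $g=f_v-\lambda$. We claim that $g$ is constant on $2Q\setminus Q$.

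The function $g$ is $2L_0$-Lipschitz and constant on our segment. Its oscillation on a parallel segment with $r_0\leq|t|\leq\varepsilon\rho$ is therefore at most $8L_0\varepsilon\rho$. For a small $\varepsilon\leq1/4$ independent of $\rho$, Lemma \ref{segment} and the remark show that $g$ depends only on $t$ in the two rectangles $|s|\leq\rho/4$, $r_0\leq\pm t\leq\varepsilon\rho$. Its slopes there in the direction $b'=b+\eta b^\perp$ have modulus at most $2L_0\eta$ and are of the form $(\lambda'-\lambda)(b')$. For small $\eta>0$ they must vanish. Thus $g$ is constant on each rectangle, and its oscillation on $B(0,\varepsilon\rho)$ is at most $8L_0r_0$.

Now consider the lines $\{\chi=\tau\}$ with $\chi\in\Pi'$ and $1<\tau\leq2$. They miss $Q$ and cover $2Q\setminus Q$. Any two of them either cross or both cross a third. Fix a ball containing $2Q$ and all the crossing points. If $\rho$ is large, the remark shows that $g$ is constant on the intersection of each line with this ball, which proves the claim.

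Finally, decompose an arbitrary $v$ along the $E_m^\lambda$. On $2Q\setminus Q$ its components have growth functions $\lambda+\gamma_\lambda$, with constants $\gamma_\lambda\in[-\infty,\infty)$. Off finitely many lines one of these is strictly the largest. Hence $f_v=\max_\lambda(\lambda+\gamma_\lambda)$ on the closure of $2Q\setminus Q$. It follows that $f_v(q)-f_v(p)\leq h(q-p)$, with equality when $v_m$ lies in the appropriate $E_m^\lambda$.
\end{proof}
By translating and rescaling, the lemma also holds for $c+\sigma Q$ and the ball $B(c,\sigma\rho)$.

To compare nearby orbits we need a telescoping estimate, of a kind familiar from \cite{Ka,DG}. Fix $b\neq0$. For $I=[sb,s'b]$ with $s<s'$, write $|I|=s'-s$ and $D_\x(I)=D_\x(sb,s'b)$.

\begin{lemma}\label{shadow}
Suppose that $D_\x(I')\leq\beta|I'|$ for all $I'\subset I$, and that
$$\lim_\omega T_m^{-1}\log\dist(p_mx_m,p_my_m)\leq-\delta<0\qquad\text{for all }p\in I.$$
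Then $\max(D_\x(I),\beta|I|-\delta)=\max(D_\y(I),\beta|I|-\delta)$.
\end{lemma}
\begin{proof}
Cut $I$ into $M$ equal pieces, and let $B_i$, $B_i'$ be the corresponding matrices along the two orbits. Up to factors $e^{o(T_m)}$, we have $\|B_i\|\leq e^{T_m\beta|I|/M}$ and $\|B_i'-B_i\|\leq e^{T_m(\beta|I|/M-\delta_M)}$, where $\delta_M=\delta-O(1/M)$. For large $M$, expanding the product gives $\|\prod B_i'-\prod B_i\|\leq2^Me^{T_m(\beta|I|-\delta_M+o(1))}$. Take the limit along $\omega$ and then let $M\to\infty$.
\end{proof}

A \emph{box} is a random point $x=\exp(u_1Y_1)\cdots\exp(u_rY_r)x_0$, where $u$ is uniformly distributed in $[0,1]^r$. We allow $r=0$. For $\Pi\subset\Delta$, the box is \emph{$(\Pi,R)$-wide} if every $Y\in\n_\chi$ with $\chi\in\Pi$ and $\|Y\|\leq R$ can be written as $\sum w_iY_i$ with $\sum|w_i|\leq1$. In that case $ax$ is a $(\Pi,Re^{-C\|a\|})$-wide box.

\begin{proposition}\label{boxes}
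For every $\Pi\subset\Delta$ and every equivariant bundle there is $K$ such that, if $T_m\to\infty$ and $x_m$ is a $(\Pi,e^{KT_m})$-wide box, then $T_m^{-1}\log\|A_{[T_mb]}(x_m)\|\to h(b)$ in probability for all $\|b\|\leq1$.
\end{proposition}
\begin{proof}
Suppose first that $\Pi$ contains all the weights in some half-plane $S$. The functions $f_m=|T_m^{-1}\log\|A_{[T_mb]}\|-h(b)|$ are uniformly bounded and have Lipschitz norm at most $e^{CT_m}$. Write $Y_S=\sum w_iY_i$ with $\sum|w_i|=O(e^{-KT_m})$. For $j\leq e^{KT_m/2}$, replacing $u$ by $u+jw$ changes the expectation of $f_m(x_m)$ by $O(e^{-KT_m/2})$. Averaging over $j$ and using Lemma \ref{equi}, we see that for large $K$ this expectation is $\int f_m\,d\mu+o(1)$. It tends to zero by \eqref{met}.

We now argue by downward induction on $\Pi$. We may assume that $b\neq0$ and that $\Pi'=\Delta\setminus\Pi$ meets every half-plane. The polygon $Q$ of Lemma \ref{polygon} is then compact. For $I=[sb,s'b]\subset[0,b]$ with $s,s'$ rational, choose $c_I\in I$ and $\sigma_I>0$ so that the endpoints of $I$ lie on the boundary of $Q_I=c_I+\sigma_IQ$. The ratio $\sigma_I/|I|$ does not depend on $I$, and $\sigma_I$ is bounded in terms of $Q$. Put $\tau_{I,\chi}=\chi(c_I)+\sigma_I$, so that $Q_I=\{\chi\leq\tau_{I,\chi},\ \chi\in\Pi'\}$. Using bases $(Y_{\chi,i})$ of the spaces $\n_\chi$ and new independent parameters, define the boxes
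$$y_m^I=\Big(\prod_{\chi\in\Pi'}\prod_i\exp\big(u_{\chi,i}\,e^{-T_m\tau_{I,\chi}}Y_{\chi,i}\big)\Big)x_m .$$

Let $K$ be large in terms of $V$ and $Q$. Every point of $B(c_I,\sigma_I\rho)\setminus Q_I$ then has a neighbourhood $U$ for which there are $\chi\in\Pi'$ and $\kappa>0$ such that, for $p\in U$ and large $m$, the box $p_my_m^I$ is $(\Pi\cup\{\chi\},e^{\kappa T_m})$-wide. Apply the induction hypothesis to the exterior powers of $V$, with $T_m$ replaced by a small multiple of itself. After shrinking $U$, we find that for $p,q\in U$ the normalized logarithms of the singular values of $A_{q_m-p_m}(p_my_m^I)$ tend in probability to the $\lambda_i(q-p)$.

Any subsequence has a further subsequence along which this convergence is almost sure for all $I$ and all such rational pairs $p,q$. Fix such an outcome and any non-principal ultrafilter on that subsequence. It suffices to prove that $D_\x(0,b)=h(b)$. By continuity, $\y^I$ is locally standard on $B(c_I,\sigma_I\rho)\setminus Q_I$, so Lemma \ref{polygon} gives
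\begin{equation}\label{chord}
D_{\y^I}(I)=h(b)|I|.
\end{equation}
For $0<\eta<1$ let $I_\eta=c_I+(1-\eta)(I-c_I)$. On $I_\eta$ we have $\chi-\tau_{I,\chi}\leq-\eta\sigma_I$ for all $\chi\in\Pi'$. Lemma \ref{shadow} therefore applies to $\x$ and $\y^I$ on $I_\eta$ and its subsegments, with $\delta=\eta\sigma_I$ and $\beta=\sup_{I'\subset[0,b]}D_\x(I')/|I'|$. By continuity,
\begin{equation}\label{upper}
D_{\y^I}(I')\leq\beta|I'|\qquad\text{for all }I'\subset I,
\end{equation}
and so $h(b)\leq\beta$. Conversely, given $\eta$, choose $I$ with $D_\x(I)>\beta|I|-\eta\sigma_I$. The triangle inequality gives $D_\x(I_\eta)>\beta|I_\eta|-\eta\sigma_I$, whence $D_{\y^I}(I_\eta)=D_\x(I_\eta)$. By \eqref{chord} and the Lipschitz property, $h(b)\geq\beta-O(\eta)$. Thus $\beta=h(b)$.

Now take $I=[0,b]$. From \eqref{chord} and \eqref{upper} we get $D_{\y^I}(I_\eta)=\beta|I_\eta|$, and Lemma \ref{shadow} gives the same equality for $\x$. Letting $\eta\to0$ completes the proof.
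\end{proof}

\begin{theorem}\label{uniform}
Every equivariant bundle has a H\"older, $\Z^k$-invariant splitting $V=\bigoplus_\lambda V_\lambda$ such that $\log\|A_a(x)v\|=\lambda(a)+o(\|a\|)$ for $a\in\Sigma$, uniformly over the unit vectors $v$ of $V_\lambda$.
\end{theorem}
\begin{proof}
Apply Proposition \ref{boxes} to the exterior powers, with $\Pi=\emptyset$ and $r=0$. Since the points $x_m$ are arbitrary, the singular values of $A_{ja}(x)$ are $e^{j\lambda_i(a)+o(j)}$ uniformly in $x$, for every $a\in\Sigma$. Choose $a$ separating the distinct exponents. By \cite{BG} there is a dominated splitting $\bigoplus V_\lambda$ for $a$, with uniform growth rate $\lambda(a)$ on $V_\lambda$. It is H\"older, and by uniqueness it is complex and $\Z^k$-invariant. It is also dominated, in the same order, for every $a'$ whose direction is close to that of $a$. Comparing singular values, we see that $a'$ has uniform growth rate $\lambda(a')$ on $V_\lambda$. Two independent such elements generate a subgroup of finite index in $\Sigma$, and the estimate follows from the cocycle identity.
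\end{proof}

\section{Holonomies and the group they generate}
Let $\pi_\lambda$ be the projections of this splitting. Each $V_\lambda$ has subexponential distortion, so the usual construction of stable holonomies applies, cf.\ \cite{KNT,KSa}. A \emph{lift} is a continuous bundle automorphism $g$ together with an element $\bar g\in N$ whose left translation it covers. Lifts form a topological group, which acts on continuous sections.

\begin{lemma}\label{holonomy}
For every half-plane $S$ there is a continuous homomorphism assigning to each $n\in N_S$ a lift $H_n(x):V_x\to V_{nx}$ of $n$. It preserves the $V_\lambda$, is H\"older in $x$, and satisfies, for some $\theta>0$,
\begin{equation}\label{hol}
aH_na^{-1}=H_{a(n)}\quad(a\in\Z^k),\qquad\|H_n(x)-H_e(x)\|\leq C|n|^\theta\quad(|n|\leq1).
\end{equation}
The map $H_n$ does not depend on $S$ and commutes with smooth equivariant bundle maps. On $\End V$ it is given by conjugation.
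\end{lemma}
\begin{proof}
Choose $a\in\Sigma$ contracting $N_S$ and put
$$H_n(x)=\lim_{j\to\infty}\sum_\lambda A_{ja}(nx)^{-1}\pi_\lambda(a^jnx)\pi_\lambda(a^jx)A_{ja}(x).$$
A map at time $j$ that preserves the $V_\lambda$ grows by at most $e^{o(j)}$ when it is conjugated back to time $0$. Consecutive terms therefore differ by at most $e^{o(j)}|a^j(n)|^\theta$. This gives exponential convergence and the estimate in \eqref{hol}. The H\"older norms of the terms grow at most exponentially, so the limit is H\"older. Each of the remaining identities holds up to an exponentially small error after conjugation by $a^j$, and hence holds exactly by the same observation. Here we use that equivariant bundle maps respect the splittings, as is clear from the growth rates.
\end{proof}

We call a section \emph{finite} if it is H\"older and its $\Sigma$-orbit spans a finite-dimensional space. Finite sections form a $\Z^k$-invariant space $\F(V)$.

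\begin{lemma}\label{finite}
A finite section is fixed by all holonomies. Conversely, a H\"older section fixed by $H(N_S)$ for a single half-plane $S$ is finite. Evaluation at any point is injective on $\F(V)$.
\end{lemma}
\begin{proof}
If $u$ is finite, so are the $\pi_\lambda u$, and we may assume that $u$ takes values in $V_\lambda$. On the span of its orbit, a H\"older norm is bounded by a multiple of the supremum norm $\|\cdot\|_0$. If $a$ contracts $n$, then for some $\theta'>0$
$$\|H_nu-u\|_0=\|a^{-j}(H_{a^j(n)}-1)a^ju\|_0\leq e^{o(j)}|a^j(n)|^{\theta'}\longrightarrow0.$$
Conversely, the H\"older sections fixed by $H(N_S)$ form an invariant space. Evaluation is injective on it because all $N_S$-orbits are dense.
\end{proof}

That relations among holonomies should lead to central extensions is an idea from \cite{DK1,VW}. In our setting it takes the following form.

\begin{proposition}\label{nilpotent}
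The group $\G$ generated by all holonomies is nilpotent of class at most $s_N+2$.
\end{proposition}
\begin{proof}
Let $\mathcal C$ be the group of central elements $g\in\G$ with $\bar g=e$. Let $\ell\subset(\R^2)^*$ be a line through $0$, with open rays $\ell^\pm$ and complementary half-planes $S^\pm$, and let $\G_\ell$ be generated by $H(N_{\ell^\pm})$. The weights in the union of one of the $S^\pm$ and one of the $\ell^\pm$ lie in a half-plane. Therefore
\begin{equation}\label{conj}
gH_ng^{-1}=H_{\bar gn\bar g^{-1}}
\end{equation}
for $g\in\G_\ell$ and $n\in N_{S^\pm}$. If $\bar g=e$, then $g$ is a H\"older section of $\End V$ fixed by $H(N_{S^+})$, so $g\in\mathcal C$ by Lemma \ref{finite}.

From now on we work in $\G/\mathcal C$, where each $\G_\ell$ projects injectively to $N$. Let $\mathcal N$ be the group of those $g$ with $\bar g\in N_{\{0\}}$ that satisfy \eqref{conj} whenever $n$ lies in the subgroup of an open ray. It contains every $g\in\G_\ell$ with $\bar g\in N_{\{0\}}$: we have just checked the rays off $\ell$, and for $\ell^\pm$ the identity follows from injectivity. Since $N_\ell=N_{\ell^\pm}N_{\{0\}}N_{\ell^\mp}$, we obtain
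$$H(N_{\ell^+})\,\mathcal N\,H(N_{\ell^-})=\G_\ell\,\mathcal N=H(N_{\ell^-})\,\mathcal N\,H(N_{\ell^+}).$$
For a half-plane $S$ whose boundary misses $\Delta$, consider the set $H(N_S)\mathcal NH(N_{-S})$. When the boundary of $S$ rotates through $\ell$, this set equals $H(N_{S^+})\G_\ell\mathcal NH(N_{S^-})$ both before and after the crossing. So it is independent of $S$. It is then stable under left multiplication by every holonomy, and must be the whole group. If $g=H_{n^+}g_0H_{n^-}$ with $g_0\in\mathcal N$ and $\bar g=e$, then $n^\pm=e$. Thus $g\in\mathcal N$, and $g$ is central by \eqref{conj}. We have shown that $\G/\mathcal C$ is a central extension of a subgroup of $N$.
\end{proof}

We now fix a line $\ell=\{\chi:\chi(b)=0\}$ and put
$$S^\pm=\{\pm\chi(b)>0\},\qquad Z=N_\ell,\qquad\e=\n_{S^+}\oplus\n_{S^-}.$$
Let $F$ be the simply connected free nilpotent Lie group of class $s_N+2$ on the vector space $\e$. It maps to $N$, and so acts on $X$. Linear automorphisms of $\e$ extend to $F$. In this way we get dilations $\delta_R$, and actions of $\Sigma$ and $Z$ that commute with them. The action of $Z$ is induced by the adjoint action; it is written $z(g)$ and preserves Haar measure.

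\begin{lemma}\label{free}
There is a continuous homomorphism $g\mapsto H_g$ from $F$ to $\G$ such that $H_{\exp Y}$ is the holonomy of Lemma \ref{holonomy} for every $Y\in\n_{S^\pm}$.
\end{lemma}
\begin{proof}
Let $(Y_i)$ be the union of bases of $\n_{S^+}$ and $\n_{S^-}$. The Lie algebra of $F$ has a basis of iterated brackets $B$ of the $Y_i$. For each of them, an iterated group commutator of elements $\exp(tY_i),\exp Y_{i'},\ldots$ has logarithm $tB$ modulo longer brackets. The ordered product of these commutators is a triangular polynomial parametrization of $F$. Hence there are fixed indices $i_1,\ldots,i_q$ and polynomials $t_j$ on $F$, with rational coefficients, such that
\begin{equation}\label{word}
g=\exp(t_1(g)Y_{i_1})\cdots\exp(t_q(g)Y_{i_q}).
\end{equation}
Define $H_g$ as the corresponding product of holonomies; it is continuous in $g$. For each $m$, the elements $\exp(Y_i/m)$ freely generate a free nilpotent group of class $s_N+2$. By Proposition \ref{nilpotent}, $H$ is therefore a homomorphism on the rational points of $F$, sending each $\exp(tY_i)$ to its holonomy. By continuity the same is true on $F$. The last claim follows because the holonomies are multiplicative on $N_{S^\pm}$.
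\end{proof}

Let $C^r_Z$ be the space of continuous sections whose derivatives of order at most $r$ along $Z$-orbits exist and are continuous, and let $\|\cdot\|_r$ be its norm. The interpolation inequality $\|u\|_r^2\leq C\|u\|_0\|u\|_{2r}$ holds, since it does on the unit ball of $Z$. Put $V^t=\bigoplus_{\lambda(b)=t}V_\lambda$, with projections $\pi^t$. The next lemma says that long holonomies vary slowly along $Z$; a bound of this type is also a starting point of \cite{RH}.

\begin{lemma}\label{slow}
The projections $\pi^t$ belong to $C_Z^\infty$. The map $z\mapsto H_{z(g)}(zx)$ is smooth on $Z$, with derivatives continuous in $(z,g,x)$. If $\Omega\subset F$ is compact, $R\geq1$ and $g\in\delta_R\Omega$, its $C^r$ norm on the unit ball is at most $C(\Omega,r,\varepsilon)R^\varepsilon$ for every $\varepsilon>0$.
\end{lemma}
\begin{proof}
The first claim follows from the section theorem, applied for each $r$ to an $a\in\Sigma$ whose direction is close enough to $b$.

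By \eqref{word} and symmetry, it suffices to prove the other claims for $n\in N_{S^-}$ with $|n|\leq CR$. Let $a_j=[jb]$ and
$$H_n^{(j)}(x)=\sum_tA_{a_j}(nx)^{-1}\pi^t(a_jnx)\pi^t(a_jx)A_{a_j}(x).$$
The distortion of $A_{a_j}$ on $V^t$ is $e^{o(j)}$. By \eqref{hol}, we get $\|H_n-H_n^{(j)}\|_0\leq Ce^{-cj}$ for all $j\geq j_0$, where $j_0=O(\log 2R)$.

The matrix $e^{-tj}A_{a_j}(x)\pi^t(x)$ is the product of the $j$ factors $e^{-t}(A_{a_{i+1}-a_i}\pi^t)(a_ix)$. Each factor has $C_Z^r$ norm $e^{o(j)}$, because $a_i$ has subexponential norm on $\n_\ell$. Each block of consecutive factors has supremum norm $e^{o(j)}$. By the Leibniz rule, the product has $C^r_Z$ norm $e^{o(j)}$, and so does its inverse on $V^t$. When $(n,x)$ is replaced by $(znz^{-1},zx)$, both $x$ and $nx$ are translated by $z$. Thus $z\mapsto H^{(j)}_{znz^{-1}}(zx)$ has $C^r$ norm $e^{o(j)}$ on the unit ball, uniformly in $n$ and $x$. By interpolation, the consecutive differences for $j\geq j_0$ are exponentially small in every $C^r$. The term with $j=j_0$ is $O(R^\varepsilon)$, and summing gives the result.
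\end{proof}

\section{Smoothness along the neutral directions}
Lemma \ref{finite} gives no control along $\n_0$. We obtain it by averaging over large subsets of $F$. For $\psi\in C_c^\infty(F)$ and $R\geq1$, put
$$M_R(\psi)u=\int_F\psi(g)\,H_{\delta_Rg}u\,dg .$$
For $Y\in\e$, let $\nabla_Y$ be the generator of $H_{\exp tY}$, and let $(Y\psi)(g)=\frac{d}{dt}\big|_{0}\psi(\exp(-tY)g)$. Then
\begin{equation}\label{average}
R\nabla_YM_R(\psi)=M_R(Y\psi),\qquad\|M_R(\psi)u\|_r\leq C(\psi,r,\varepsilon)R^\varepsilon\|u\|_r .
\end{equation}
The identity is immediate. The estimate follows from Lemma \ref{slow} after the change of variables
$$(M_R(\psi)u)(zx)=\int_F\psi(z(g))\,H_{z(\delta_Rg)}(zx')\,u(zx')\,dg,\qquad x'=(\delta_Rg)^{-1}x .$$

\begin{proposition}\label{decay}
If $\int\psi=0$, there are $c,C>0$ such that $\|M_R(\psi)u\|_0\leq CR^{-c}\|u\|_1$ for all $u\in C^1_Z$ and $R\geq1$.
\end{proposition}
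\begin{proof}
The function $\psi$ is the divergence of a compactly supported vector field. Since $\e$ generates the Lie algebra of $F$, it is a finite sum of functions $Y\psi'$ with $Y\in\e$ and $\psi'\in C_c^\infty(F)$. We may thus assume that $\psi=Y_0\psi'$. By Lemma \ref{slow} we may also assume that $u$ takes values in a single $V^t$. If the claim fails, there are $R_m\to\infty$ and sections $u_m$ of $V^t$ with
\begin{equation}\label{fail}
\|u_m\|_1=1,\qquad\|M_{R_m}(Y_0\psi')u_m\|_0\geq R_m^{-1/m}.
\end{equation}

Call a complex sequence $(\kappa_m)$ \emph{moderate} if $\lim_\omega\log|\kappa_m|/\log R_m\leq0$, and \emph{negligible} if this limit is negative. The moderate sequences modulo the negligible ones form a field $\K\supset\C$. It is algebraically closed, because the roots of a monic polynomial with moderate coefficients are moderate.

Write $\partial_Y=R_m\nabla_Y$. Let $\M$ consist of the sequences $w=(w_m)$ of sections of $V^t$ that are smooth vectors for the action of $F$ on continuous sections, and for which all $\partial_{Y_1}\cdots\partial_{Y_j}w_m$, with $j\geq0$ and $Y_i\in\e$, lie in $C^1_Z$ and have moderate norm there. By \eqref{average}, $\M$ contains $(M_{R_m}(\psi')u_m)$. It is stable under $\Sigma$ and the $\partial_Y$, and $a\partial_Ya^{-1}=\partial_{aY}$. Let $\M_0$ consist of those $w$ for which $\|w_m\|_0$ is negligible. It is stable under the same operators, since Taylor's formula and Lemma \ref{slow} give
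$$\|\partial_Yw_m\|_0\leq C_\varepsilon R_m^\varepsilon\big(s^{-1}\|w_m\|_0+s\|\partial_Y^2w_m\|_0\big),\qquad0<s\leq1 .$$

We claim that the $\K$-vector space $E=\M/\M_0$ has dimension at most $d$. It suffices to show that $w\in\M_0$ whenever $\|w_m(o)\|$ is negligible. Put $Y=Y_{S^+}$. For $j\leq R_m^{1/2}$ we have
$$\|H_{\exp(jY)}w_m-w_m\|_0\leq C_\varepsilon R_m^{\varepsilon-1/2}\|\partial_Yw_m\|_0 .$$
So $w_m$ is uniformly negligible at the points $\exp(jY)o$, which are $CR_m^{-c}$-dense by Lemma \ref{equi}. Every point of $X$ is obtained from one of these by a translation $n^+zn^-$, where $n^\pm\in N_{S^\pm}$ and $z\in Z$ have size $O(R_m^{-c})$. The bounds on the first derivatives of $w_m$ along $\e$ and $Z$ now prove the claim.

Choose $a\in\Sigma$ with direction so close to $b$ that
\begin{equation}\label{gap}
|\lambda(a)-\lambda'(a)|<|\chi(a)|
\end{equation}
for all exponents $\lambda,\lambda'$ of $V^t$ and all weights $\chi\notin\ell$. Let $\kappa=(\kappa_m)$ be an eigenvalue of $a$ on $E$. The supremum norm of an eigenvector is not negligible. Hence, for each $j\in\Z$, the number $\lim_\omega|\kappa_m|^j$ is at most the norm of $a^j$ on continuous sections of $V^t$. By Theorem \ref{uniform}, $\log\lim_\omega|\kappa_m|$ lies between the least and the greatest of the $\lambda(a)$ occurring in $V^t$.

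The eigenvalues of conjugation by $a$ on $\End E$ are ratios of two such $\kappa$. The eigenvalues of $a$ on $\e$ are complex numbers of modulus $e^{\chi(a)}$ with $\chi\notin\ell$. By \eqref{gap} the two sets are disjoint. The map $Y\mapsto\partial_Y$ from $\e\otimes\K$ to $\End E$ intertwines the two operators, so it is zero. In particular, $\partial_{Y_0}M_{R_m}(\psi')u_m$ has negligible norm, contrary to \eqref{fail}.
\end{proof}

All our classification results will be derived from the following theorem.

\begin{theorem}\label{exact}
Finite sections are smooth. If $\Phi:V\to V'$ is a smooth, surjective, equivariant bundle map, then $\Phi(\F(V))=\F(V')$.
\end{theorem}
\begin{proof}
Fix $\phi\in C_c^\infty(F)$ with integral one. Then $M_{2R}(\phi)-M_R(\phi)=M_R(\psi)$ for a fixed $\psi$ with integral zero. Let $u$ be a smooth section. By Proposition \ref{decay}, \eqref{average} and interpolation, the limit $Pu=\lim_jM_{2^j}(\phi)u$ exists in every $C^r_Z$, and
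$$\|Pu-M_R(\phi)u\|_0\leq CR^{-c}\|u\|_1,\qquad R=2^j .$$
Since $\nabla_YM_R(\phi)u\to0$ for $Y\in\e$, the section $Pu$ is fixed by $F$. It is therefore H\"older along $N_{S^\pm}$ by \eqref{hol}, and it is Lipschitz along $Z$. So $Pu$ is H\"older, and it is finite by Lemma \ref{finite}.

Conversely, let $v\in\F(V)$, so that $M_R(\phi)v=v$. Mollification gives smooth sections $u_\delta$ with $\|u_\delta-v\|_0\leq C\delta^{\theta'}$ and $\|u_\delta\|_1\leq C/\delta$, for some $\theta'>0$. Hence
$$\|Pu_\delta-v\|_0\leq CR^{-c}\delta^{-1}+C_\varepsilon R^\varepsilon\delta^{\theta'}.$$
This tends to zero if $\delta=R^{-c/2}$ and $\varepsilon$ is small. The range of $P$ is finite-dimensional, so it contains $v$. Thus $v\in C_Z^\infty$.

This holds for every line $\ell$. If $(Y_i)$ is a basis of $\n$ made of weight vectors, viewed as vector fields on $X$, then $\sum_iY_i^{2r}v$ is continuous for every $r$. By elliptic regularity $v$ is smooth.

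Finally, a section $v'\in\F(V')$ is now known to be smooth, so $v'=\Phi u$ for some smooth $u$. As $\Phi$ commutes with holonomies, $\Phi Pu=Pv'=v'$. The other inclusion is clear.
\end{proof}

\begin{corollary}
The splitting of Theorem \ref{uniform} is smooth. Every H\"older conjugacy between smooth matrix cocycles is smooth.
\end{corollary}
\begin{proof}
The projections $\pi_\lambda$ are finite sections of $\End V$, and a H\"older conjugacy is a finite section of $\Hom(V,V')$.
\end{proof}

\section{Homogeneous extensions}
Let $G$ be a Lie group, not necessarily linear or connected. A \emph{$G$-extension} is a smooth principal $G$-bundle $\mathcal P\to X$ with an action of $\Z^k$ by smooth bundle automorphisms covering the given action. Smooth $G$-valued cocycles are the extensions with $\mathcal P=X\times G$.

The algebraic examples are as follows. Let $L$ be a connected, simply connected Lie group with an action of $\Z^k$ by automorphisms and an equivariant surjective homomorphism onto $N$. Let $\Lambda\subset L$ be the preimage of $\Gamma$, and let $\varrho:\Lambda\rtimes\Z^k\to G$ be a smooth homomorphism. Then $\Z^k$ acts on the bundle $L\times_\Lambda G$ over $L/\Lambda=X$ by
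$$a[g,\gamma]=[a(g),\varrho(a)\gamma].$$
We call such an extension \emph{homogeneous}. The main result of the paper is that there are no others.

\begin{theorem}\label{main}
Let $\Z^k$ act by automorphisms of a compact nilmanifold $N/\Gamma$, and suppose that it contains a $\Z^2$ whose non-zero elements are ergodic. For every Lie group $G$, every $G$-extension is smoothly isomorphic to a homogeneous one, with $\dim L\leq\dim N+\dim G$.
\end{theorem}
\begin{proof}
The Atiyah bundle $\mathcal J=T\mathcal P/G$ is a real equivariant bundle that maps onto $TX$. Its sections are the $G$-invariant vector fields on $\mathcal P$. The generators of left translations are finite sections of $TX$, and by Lemma \ref{finite} there are no others. By Theorem \ref{exact}, the space $\F(\mathcal J)$ consists of smooth vector fields and maps onto these generators. It is $\Z^k$-invariant and has dimension at most $\dim N+\dim G$. It is also a Lie algebra, since the bracket of two smooth finite sections is finite.

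These vector fields are complete because $X$ is compact. By Palais' theorem \cite{Pa}, a finite-dimensional Lie algebra of complete vector fields integrates to an action of a simply connected Lie group. We thus get a group $L$ acting on $\mathcal P$ by bundle automorphisms and a surjection $L\to N$. We also get an action of $\Z^k$ on $L$ such that $a(gp)=a(g)\,ap$. Choose $p_0$ in the fibre over $o$, which is preserved by $\Lambda\rtimes\Z^k$, and define $\varrho$ by $gp_0=p_0\varrho(g)$. The map $[g,\gamma]\mapsto gp_0\gamma$ is the required isomorphism.
\end{proof}

For matrix cocycles the result can be made explicit. Let $N'$ be a central extension of $N$ by $\R$, with a lattice $\Gamma'$ that projects onto $\Gamma$ and meets $\R$ in $\Z$. Suppose that the action lifts to an action by automorphisms of $N'$ that preserve $\Gamma'$ and fix $\R$ pointwise. The line bundle associated with the circle bundle $N'/\Gamma'\to X$ is then equivariant, and we call it a \emph{theta bundle}.

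\begin{theorem}\label{theta}
Every equivariant bundle is virtually isomorphic to a direct sum $\bigoplus_i\Theta_i\otimes W_i$, where the $\Theta_i$ are theta bundles and the $W_i$ are constant.
\end{theorem}
\begin{proof}
We first arrange that $L$ is nilpotent. Each fibre $V_x$ is a module over the finite-dimensional algebra $\mathcal K=\F(\End V)$. Its isomorphism class is a $GL_d(\C)$-orbit $O_x$ in the space of linear maps $\mathcal K\to M_d(\C)$. By Lemma \ref{finite}, $O_x$ is constant along the dense orbits of $N_S$, so $O_y\subset\overline{O_x}$ for all $x,y$. Orbits of an algebraic group are locally closed submanifolds. Hence all the $O_x$ coincide, and $V$ has smooth local frames in which every element of $\mathcal K$ is constant.

View the sections of the Atiyah bundle $\mathcal J$ of the frame bundle as first order operators on sections of $V$. The frames just found show that the operators commuting with $\mathcal K$ are the sections of a smooth invariant subbundle $\mathcal J'$, which still maps onto $TX$. Repeat the proof of Theorem \ref{main} with $\F(\mathcal J')$. The kernel of $\F(\mathcal J')\to\F(TX)$ lies in $\mathcal K$, so it is central. Thus $V=L\times_\Lambda\C^d$, where $L$ is a central extension of $N$.

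Passing to a finite cover, we may assume that the Zariski closure of $\varrho(\Lambda)$ is connected. Being nilpotent, it is the product of a central torus and a unipotent group $U$. So $\C^d=\bigoplus_\tau E_\tau$, where the $\tau$ are distinct characters of $\Lambda$ and $\tau^{-1}\varrho$ is unipotent on $E_\tau$. Passing to a subgroup of finite index in $\Z^k$, we may assume that each $\tau$ is invariant. Put $\tau_1=\tau/|\tau|$.

On $E_\tau$, the representation $\tau_1^{-1}\varrho$ of $\Lambda$ takes values in the simply connected nilpotent group $\R_{>0}\,U|_{E_\tau}$. By Mal'cev's theorem \cite[Theorem 2.11]{Ra}, a continuous homomorphism from a closed cocompact subgroup of $L$ to such a group extends uniquely to $L$. Call the extension $\tilde\varrho$. Uniqueness gives $\tilde\varrho(a(g))=\varrho(a)\tilde\varrho(g)\varrho(a)^{-1}$. Let $\Theta=L\times_\Lambda\C$ be defined by $\tau_1$, with $a[g,\zeta]=[a(g),\zeta]$. Then
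$$[g,v]\longmapsto[g,1]\otimes\tilde\varrho(g)v$$
identifies $L\times_\Lambda E_\tau$ with the tensor product of $\Theta$ and the constant bundle given by $\varrho(a)|_{E_\tau}$.

Finally, $L\times\R$ acts transitively on the unit circle bundle of $\Theta$, with stabilizer $\{(g,t)\in\Lambda\times\R:\tau_1(g)e^{2\pi it}=1\}$. The identity component of the stabilizer is central and invariant. Dividing by it exhibits $\Theta$ as a theta bundle.
\end{proof}

Whether the twists are really needed can be read off from the cohomology of $X$.

\begin{corollary}\label{criterion}
If no non-zero class in $H^2(X;\Q)$ has a finite $\Z^k$-orbit, then every equivariant bundle is virtually constant. In particular, every smooth $GL_d(\C)$-valued cocycle is virtually smoothly cohomologous to a constant. If such a class exists, then there is virtually a theta bundle that is not virtually constant.
\end{corollary}
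\begin{proof}
By Nomizu's theorem \cite{No}, the real cohomology of $X$ and of its finite covers is that of $\n$. Under the first hypothesis, the extension $N'$ defining a theta bundle splits, because its class is invariant. The homomorphisms $N'\to\R$ that restrict to the identity on $\R$ then form an affine space over $\Hom(N,\R)$. An ergodic element $a$ does not have the eigenvalue $1$ on $\Hom(N,\R)$. So it has a unique fixed point $\xi$ in this affine space, and $\xi$ is fixed by the whole acting group. The function $e^{2\pi i\xi}$ defines an invariant character of $\Gamma$, which has finite order since $a-1$ has finite cokernel on $\Gamma/[\Gamma,\Gamma]$. On the cover given by its kernel, $\xi$ is an invariant trivialization of the circle bundle. Now apply Theorem \ref{theta}.

Conversely, let a non-zero rational class be fixed by a subgroup $\Sigma_1$ of finite index in $\Z^k$, and let $\n'$ be the corresponding rational central extension of $\n$. The rational lifts of elements of $\Sigma_1$ that fix the kernel of $\n'\to\n$ form an extension of $\Sigma_1$ by $H^1(X;\Q)$. The centralizer of a lift of an ergodic element $a$ splits this extension, because $a-1$ is invertible on $H^1(X;\Q)$. The resulting commuting automorphisms have algebraic units as eigenvalues, so they preserve a lattice $\mathcal L$ in $\n'_\Q$. For sufficiently divisible $m$, the set $\exp(m\mathcal L)$ is an invariant lattice subgroup that projects into $\Gamma$. This gives a theta bundle over a finite cover, with non-zero rational Chern class. It is not even topologically trivial on any further finite cover.
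\end{proof}

\section{An outlook on the remaining cases}
Three extensions are not covered by our arguments. The first concerns H\"older cocycles over actions with $\n_0\neq0$. Smoothness along the neutral directions is used in Lemma \ref{slow}, and the Atiyah bundle is not defined without derivatives. The second concerns cocycles with values in diffeomorphism groups, where the analogue of $\mathcal J$ has infinite rank. Theorem \ref{main} shows that no bunching is needed for a classification when the values lie in a finite-dimensional Lie group, but it does not decide whether the bunching assumed in \cite{DX} is necessary in general. The third is the passage to arbitrary compact homogeneous spaces. There one would need substitutes for the equidistribution of boxes and for the nilpotency of the group generated by the holonomies.

\end{document}
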